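\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\er}{\hfill$\Diamond$}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fk}{{\mathfrak k}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fv}{{\mathfrak v}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fw}{{\mathfrak w}}
\newcommand{\TX}{{\widetilde X}}
\newcommand{\TM}{{\widetilde M}}
\newcommand{\Ga}{{\Gamma}}
\newcommand{\ga}{{\gamma}}
\newcommand{\om}{{\omega}}
\newcommand{\si}{{\sigma}}
\newcommand{\de}{{\delta}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\rd}{{\rm d}}
\newcommand{\rT}{{\rm T}}
\newcommand{\ev}{{\rm ev}}
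\newcommand{\bi}{{\bf i}}
\newcommand{\bj}{{\bf j}}
\newcommand{\MS}{{\medskip}}
\newcommand{\NI}{{\noindent}}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{subsection}

\newenvironment{itemlist}
 {\begin{list}{$\bullet$}{\setlength{\itemsep}{.5ex}\setlength{\leftmargin}{2.5ex}}}
 {\end{list}}

\title{Monotone symplectic manifolds that are not uniruled}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{symplectic Fano manifold, uniruled manifold, Gromov--Witten invariant, pseudoholomorphic sphere, Gromov width, twistor space}
\subjclass[2020]{53D45, 53D35, 32Q65, 53C28, 14J45}

\begin{document}

\begin{abstract}
By a theorem of Mori, every point of a Fano manifold lies on a rational curve. We show that the symplectic analogue of this theorem is false. There is a closed symplectic $14$-manifold with $c_1=[\om]$, together with a compatible almost complex structure, in which a nonempty open set meets no pseudoholomorphic sphere. In particular, all its genus zero Gromov--Witten invariants with a point constraint vanish. Its finite covers have arbitrarily large Gromov width.
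\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}\label{ss:over}\hspace{1mm}\\ \vspace{-3mm}

The theory of virtual fundamental classes, in the form given to it by McDuff--Wehrheim \cite{MW}, Pardon \cite{Pa} or Hirschi--Swaminathan \cite{HS}, serves to define Gromov--Witten invariants for all closed symplectic manifolds. It does not say when these invariants are nonzero, and so when holomorphic curves must exist. For projective manifolds the basic answer is due to Mori \cite{Mo}: positivity of the first Chern class produces rational curves through every point. This paper is about the corresponding statement in symplectic geometry.

A closed symplectic manifold $(X,\om)$ is called {\bf monotone}, or {\bf symplectic Fano}, if
$$
c_1(X)=[\om]\;\in\; H^2(X;\R),
$$
possibly after multiplying $\om$ by a positive constant. We stress that this is an identity of cohomology classes, and not just of their values on spheres. The manifold is called {\bf uniruled} if it has a nonzero genus zero Gromov--Witten invariant, in a class $A\ne 0$, with one of the constraints a point. In that case, for every tame almost complex structure $J$, each point of $X$ lies on a nonconstant $J$-holomorphic sphere. By Mori's theorem and an argument of Koll\'ar \cite{Ko} and Ruan \cite{Ru}, every Fano manifold is uniruled in this sense. Whether every monotone symplectic manifold is uniruled is one of the first questions of symplectic birational geometry; see \cite{LR} and \cite[Chapter~14]{MS1} for background. We answer it in the negative.

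\MS
\NI {\bf Theorem A.}\,\,{\it
There is a closed connected symplectic manifold $(X,\om)$ of dimension $14$ with $c_1(X)=[\om]$ that has the following properties.
\begin{itemlist}
\item There are an $\om$-compatible almost complex structure $J'$ and a nonempty open set $U\subset X$ such that no nonconstant $J'$-holomorphic sphere meets $U$.
\item Every genus zero Gromov--Witten invariant of $X$ in a nonzero class with a point constraint vanishes. Thus $X$ is not uniruled.
\end{itemlist}
Such manifolds also exist in dimension $30$ and in every even dimension $\ge 168$.}
\MS

The first assertion involves no bound on the area of the spheres and no regularization. So the conclusion cannot be changed by using descendants, other coefficients, or a different construction of the virtual class. The $14$-dimensional example is
$$
X=\Ga\,\backslash\, {\rm Sp}(2,1)\,/\,\bigl({\rm U}(2)\times {\rm Sp}(1)\bigr),
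$$
where $\Ga$ is any torsion free cocompact lattice. It is a bundle of quadric threefolds over a quaternionic hyperbolic $8$-manifold. A more general statement is given in Theorem~\ref{thm:main}.

A Fano manifold of complex dimension $n$, with a K\"ahler form in the class $c_1$, has Gromov width at most $n+1$. This follows from Mori's bound on the degree of the rational curves, the Koll\'ar--Ruan argument, and Gromov's proof of nonsqueezing \cite{Gr}. No bound of this kind survives in the symplectic category.

\MS
\NI {\bf Theorem B.}\,\,{\it
The finite covers of the $14$-manifold in Theorem~A, all of which satisfy $c_1=[\om]$, have arbitrarily large Gromov width.}
\MS

Two further results of Mori theory produce rational curves under weaker hypotheses. Bend and break \cite{Mo} needs only a single curve on which $c_1$ is positive, and the criterion of Miyaoka--Mori \cite{MM} needs only $c_1\cdot[\om]^{n-1}>0$. The following much simpler example shows that these hypotheses do not force a symplectic manifold to contain even one sphere.

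\MS
\NI {\bf Proposition C.}\,\,{\it
There is a closed aspherical symplectic $10$-manifold $(Y,\om)$ with $c_1(Y)\cdot[\om]^4>0$ that has a nonzero Gromov--Witten invariant, of genus at least two, in a class $A$ with $c_1(A)>0$.}
\MS

The earlier evidence pointed towards a positive answer. In dimension four, Seiberg--Witten theory shows that $c_1\cdot[\om]>0$ forces $X$ to be rational or ruled (Liu \cite{Liu}, Ohta--Ono \cite{OO}). In all dimensions, McDuff \cite{Mc} proved uniruledness in the presence of a Hamiltonian circle action, and Hu--Li--Ruan \cite{HLR} proved that uniruledness is invariant under birational cobordism. See \cite{Ho,Ta} for recent results that carry other parts of the theory of rational curves over to symplectic manifolds. Monotone manifolds that are not K\"ahler were found by Fine--Panov \cite{FP} among Reznikov's twistor spaces of hyperbolic manifolds \cite{Re}. Evans \cite{Ev} computed the quantum cohomology of the $12$-dimensional ones, and these are uniruled.

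The manifolds in Theorem~A are not new. They are compact quotients of adjoint orbits, whose first Chern classes were studied systematically by Della Vedova \cite{DV} and Della Vedova--Gatti \cite{DG}. What we prove is that a few of the monotone members of this class fail to be uniruled. Like the examples of \cite{FP}, they have infinite fundamental group. Our arguments do not decide the question for simply connected manifolds, or in dimensions $6$ to $12$.

\subsection{Outline of the construction}\hspace{1mm}\\ \vspace{-3mm}

Apart from standard facts about Lie groups, comparison geometry and holomorphic curves, the proofs are self-contained. The main steps are as follows.

\begin{itemlist}
\item In \S\ref{s:hom} we attach a symplectic manifold $X=\Ga\backslash G/H$ to a suitable element $z$ in the Lie algebra of a noncompact simple group $G$. It fibers over the locally symmetric space $M=\Ga\backslash G/K$. We isolate two conditions on $z$. The first, {\bf positivity}, says that $X$ is monotone. The second, {\bf largeness}, says that $z$ lies in a copy of $\mathfrak{sl}_2(\R)$ of a particular kind. For the twistor spaces of real hyperbolic manifolds the two conditions exclude each other. They hold together for ${\rm Sp}(2q,q)$ and for the rank one form of ${\rm F}_4$.

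\item The homogeneous almost complex structure $J$ has spheres through every point, because the fibers of $X\to M$ are complex flag manifolds. A strictly convex function on the universal cover $\TM$ gives an exact $2$-form $\si$ on $\TX$ that is nonnegative on $J$-complex lines and vanishes exactly on the vertical ones (Lemma~\ref{le:levi}). This expresses the well known fact that $J$-holomorphic curves project to minimal surfaces \cite{ES,BR}.

\item The form $\si$ also pairs vertical with horizontal vectors. Largeness implies that at some points no nonzero vertical vector is in the kernel of this pairing. Near such a point we tilt $J$ so that $\si$ becomes strictly positive on all complex lines (Proposition~\ref{prop:tilt}). By Stokes' theorem, no closed curve in $\TX$ then passes through this point. The perturbation is modeled on Lee's use of $(2,0)$-forms on K\"ahler surfaces \cite{Lee}.

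\item To descend to $X$ we must repeat the perturbation along an orbit of $\Ga$, and $\si$ is adapted to just one of the copies. So we must show that no sphere, however large its area, meets two copies. This is Proposition~\ref{prop:conf}, which uses negative curvature. It is a relative of the classical fact that small distant boundary curves bound no connected minimal surface \cite{Hi}, and the barriers are $2$-convex functions as in \cite{HL}.

\item Theorem~B is proved in \S\ref{s:width}, independently of \S\ref{s:spheres}. Suitably rescaled, the adjoint orbit $\TX$ converges to a nilpotent orbit, a degeneration familiar from representation theory \cite{BV}. Largeness ensures that the limit has the same dimension as $\TX$. A Darboux ball in the limit then yields arbitrarily large balls in $\TX$.

\item Proposition~C is proved in Appendix~\ref{s:asph}.
\end{itemlist}

\section{Locally homogeneous symplectic manifolds}\label{s:hom}

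Throughout, $G$ is a connected noncompact simple Lie group with trivial center, $K\subset G$ is a maximal compact subgroup, and $\fg=\fk\oplus\fp$ is the Cartan decomposition. We denote by $\langle\cdot,\cdot\rangle$ the negative of the Killing form. It is positive definite on $\fk$ and negative definite on $\fp$, and $\langle[a,b],c\rangle=\langle a,[b,c]\rangle$.

\subsection{Twistor elements}\label{ss:tw}\hspace{1mm}\\ \vspace{-3mm}

\begin{defn}\label{def:tw}
An element $z\in\fk$ is a {\bf twistor element} if
\begin{enumerate}
\item[(i)] $(\ad z)^2=-1$ on $\fp$;
\item[(ii)] $\fk=\fh\oplus\fv$, where $\ad z=0$ on $\fh$ and $(\ad z)^2=-4$ on $\fv$;
\item[(iii)] the center of $\fh$ is $\R z$.
\end{enumerate}
We write $\dim\fp=2n_1$ and $\dim\fv=2n_2$. A twistor element is {\bf positive} if $2n_2>n_1$. It is {\bf large} if there is $x\in\fp$ with
\begin{equation}\label{eq:large}
[x,[z,x]]=-z .
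\end{equation}
\end{defn}

Fix a twistor element $z$. On $\fm:=\fp\oplus\fv$ we define a complex structure $J$ and an inner product $g$, for which $\fp\perp\fv$, by
$$
J=-\ad z,\quad g=-\langle\cdot,\cdot\rangle\quad\text{on }\fp,
\qquad\qquad
J=\tfrac12\ad z,\quad g=2\langle\cdot,\cdot\rangle\quad\text{on }\fv .
$$
Since $\ad z$ is skew, $J$ is orthogonal. Let $\fg_k\subset\fg\otimes\C$ be the eigenspace of $\ad z$ with eigenvalue $ik$. Then $[\fg_k,\fg_l]\subset\fg_{k+l}$ and
$$
\fh\otimes\C=\fg_0,\qquad \fp\otimes\C=\fg_1\oplus\fg_{-1},\qquad \fv\otimes\C=\fg_2\oplus\fg_{-2}.
$$

\begin{lemma}\label{le:bracket}
For $a\in\fv$ and $b\in\fp$ we have $[Ja,b]=[a,Jb]=-J[a,b]$.
\end{lemma}

\begin{proof}
We extend everything complex linearly. Since $\fg_{\pm3}=0$, it suffices to treat the case $a\in\fg_2$, $b\in\fg_{-1}$ and its conjugate. Now $J$ acts by $i$ on $\fg_2\oplus\fg_{-1}$ and by $-i$ on $\fg_1$, which contains $[a,b]$. So all three expressions equal $i[a,b]$.
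\end{proof}

\begin{lemma}\label{le:sl2}
Suppose that $x\in\fp$ satisfies \eqref{eq:large}, and let $y:=[z,x]$.
\begin{enumerate}
\item[(i)] The map $\fv\to\fp$, $a\mapsto[a,x]$, is injective.
\item[(ii)] $\Ad(\exp ty)\,z=(\cosh t)\, z+(\sinh t)\, x$ for all $t\in\R$.
\item[(iii)] The centralizer of $z+x$ in $\fg$ has the same dimension as $\fh$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $x=x_++x_-$ with $x_\pm\in\fg_{\pm1}$. Then $y=ix_+-ix_-$, and \eqref{eq:large} becomes $[2x_+,2x_-]=-2iz$. Moreover, $\ad(-2iz)$ acts on $\fg_k$ by $2k$. So $(2x_+,-2iz,2x_-)$ is a standard basis of a subalgebra $\mathfrak s\cong\mathfrak{sl}_2(\C)$, and $\fg_k$ is the weight space of weight $2k$ for the action of $\mathfrak s$ on $\fg\otimes\C$.

Let $a=a_++\overline{a_+}\in\fv$ with $a_+\in\fg_2$. The component of $[a,x]$ in $\fg_1$ is $[a_+,x_-]$. The lowering operator $\ad x_-$ is injective on spaces of positive weight, so this component vanishes only if $a=0$. This proves (i).

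Claim (ii) follows from $[y,z]=x$ and $[y,x]=z$. These relations also give $[y,z+x]=z+x$, so that $z+x$ is a nonzero nilpotent element of $\mathfrak s$. Its kernel in every irreducible representation of $\mathfrak s$ is therefore a line. Since all weights of $\fg\otimes\C$ are even, each irreducible summand also meets $\fg_0$ in a line. So both dimensions in (iii) equal the number of summands.
\end{proof}

\subsection{The symplectic form and the first Chern class}\label{ss:c1}\hspace{1mm}\\ \vspace{-3mm}

Let $H\subset K$ be the centralizer of $z$ in $K$. It is compact with Lie algebra $\fh$, and its adjoint action preserves $\fp,\fv,J$ and $g$. We consider the fibration
$$
\pi\,:\;\TX:=G/H\;\longrightarrow\;\TM:=G/K .
$$
Given $\phi\in G$, we use left translation by $\phi$ to identify $\rT_{\phi H}\TX$ with $\fm$ and $\rT_{\phi K}\TM$ with $\fp$. Then $\rd\pi$ is the projection $\fm\to\fp$. We call vectors in $\fv$ {\bf vertical} and vectors in $\fp$ {\bf horizontal}. The tensors $J$ and $g$ extend $G$-invariantly to $\TX$. Similarly, $g|_\fp$ gives the symmetric space $\TM$ a complete metric of nonpositive curvature. If $G$ has real rank one, then the curvature is bounded above by a negative constant.

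By Borel's theorem \cite{Bo} and Selberg's lemma, $G$ contains torsion free cocompact lattices. Any such lattice $\Ga$ acts freely on $\TM$, and we obtain closed connected manifolds
$$
X:=\Ga\backslash\TX\;\longrightarrow\;M:=\Ga\backslash\TM,\qquad\qquad \dim X=2(n_1+n_2).
$$
We use the same letter for an invariant tensor on $\TX$ and the tensor that it induces on $X$. The next lemma is a special case of the computations in \cite{DV}. We include the proof because the sign is what matters.

\begin{lemma}\label{le:c1}
The formula $\om(a,b):=\langle z,[a,b]\rangle$ for $a,b\in\fm$ defines an invariant symplectic form on $\TX$ that satisfies $\om(a,Jb)=g(a,b)$. Moreover,
$$
c_1(X)=\frac{2n_2-n_1}{2\pi\langle z,z\rangle}\;[\om]\;\in\;H^2(X;\R).
$$
In particular, $X$ is monotone if $z$ is positive.
\end{lemma}

\begin{proof}
We have $\om(a,b)=\langle[z,a],b\rangle=g(Ja,b)$ by the definitions of $J$ and $g$. So $\om$ is nondegenerate and $J$ is compatible with it. If $\theta$ is the left invariant Maurer--Cartan form, then the pullback of $\om$ to $G$ is $-\rd\langle z,\theta\rangle$. Hence $\om$ is closed.

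The $\fh$-component of $\theta$ is an invariant connection on the principal bundle $G\to G/H$, with curvature $(a,b)\mapsto-[a,b]_\fh$ for $a,b\in\fm$. It induces an invariant complex linear connection on $\rT\TX=G\times_H\fm$. Define $\chi:\fh\to\R$ by $\tr_\C(\ad c\,|_{\fm})=i\chi(c)$, where the trace is taken with respect to $J$. Then the first Chern form of this connection is
$$
(a,b)\;\longmapsto\;\tfrac{i}{2\pi}\tr_\C\bigl(-\ad[a,b]_\fh\bigr)=\tfrac1{2\pi}\chi\bigl([a,b]_\fh\bigr).
$$
By Definition~\ref{def:tw}~(iii), $\fh$ is the orthogonal sum of $\R z$ and $[\fh,\fh]$. Since $\chi$ vanishes on $[\fh,\fh]$, it equals $\chi(z)\langle z,\cdot\rangle/\langle z,z\rangle$. So the Chern form is $\frac{\chi(z)}{2\pi\langle z,z\rangle}\om$, and this identity of invariant forms descends to $X$. Finally, $\ad z=-J$ on $\fp$ and $\ad z=2J$ on $\fv$, which gives $\chi(z)=2n_2-n_1$.
\end{proof}

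\subsection{Examples}\label{ss:ex}\hspace{1mm}\\ \vspace{-3mm}

In each example $G$ is the adjoint group of the given Lie algebra.

\begin{example}\label{ex:sp}\rm
Let $\bi,\bj$ be the standard anticommuting imaginary quaternions, and let $\C=\R+\R\bi$. The Lie algebra $\fg=\mathfrak{sp}(m,q)$ consists of the quaternionic block matrices
$$
\begin{pmatrix}P&\xi\\ \xi^*&Q\end{pmatrix},\qquad P^*=-P,\quad Q^*=-Q,
$$
where $\xi$ has size $m\times q$. Here $\fk=\{\xi=0\}$ and $\fp=\{P=Q=0\}$, and we denote an element of $\fp$ by its block $\xi$. Let $z\in\fk$ be given by $P=\bi\,1_m$ and $Q=0$. Then $[z,\xi]=\bi\xi$.

Each $P$ is uniquely a sum $P_0+S\bj$ with $P_0\in\mathfrak u(m)$ and $S$ a complex symmetric matrix, and $[z,P_0+S\bj]=2\bi S\bj$. So $z$ is a twistor element with
$$
\fh=\mathfrak u(m)\oplus\mathfrak{sp}(q),\qquad n_1=2mq,\qquad n_2=\tfrac12m(m+1).
$$
Since $2n_2-n_1=m(m+1-2q)$, it is positive exactly when $m\ge2q$.

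We claim that $z$ is large when $m=2q$. The bracket of $\xi,\xi'\in\fp$ has diagonal blocks $\xi\xi'^*-\xi'\xi^*$ and $\xi^*\xi'-\xi'^*\xi$. Take
$$
x=\frac1{\sqrt2}\begin{pmatrix}1_q\\ \bj\,1_q\end{pmatrix},
\qquad\text{so that}\qquad
xx^*=\frac12\begin{pmatrix}1_q&-\bj\,1_q\\ \bj\,1_q&1_q\end{pmatrix}.
$$
Then the diagonal blocks of $[x,\bi x]$ are
$$
-xx^*\bi-\bi xx^*=-\bi\,1_{2q}
\qquad\text{and}\qquad
2x^*\bi x=(\bi-\bj\bi\bj)\,1_q=0 .
$$
Thus \eqref{eq:large} holds. We conclude that $\mathfrak{sp}(2q,q)$ has a twistor element that is both positive and large, and that $\dim X=12q^2+2q$. For $q=1$ the group has real rank one, and $n_1=4$, $n_2=3$, $\dim X=14$.
\er
\end{example}

\begin{example}\label{ex:f4}\rm
Let $\fg$ be the real form of $\mathfrak f_4$ of real rank one. Here $\fk=\mathfrak{so}(9)$, and $\fp=\R^{16}$ is its spin representation. So there are $g$-symmetric endomorphisms $E_1,\dots,E_9$ of $\fp$ that square to $1$ and anticommute, such that $\ad$ identifies $\fk$ with the span of the products $E_kE_l$ for $k<l$. These products form an orthogonal basis of $\fk$.

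The element $z=E_1E_2$ squares to $-1$. It anticommutes with $E_1E_k$ and $E_2E_k$ for $k\ge3$, and it commutes with the other basis elements. Hence $z$ is a twistor element with $\fh=\R z\oplus\mathfrak{so}(7)$, $n_1=8$ and $n_2=7$. In particular, it is positive.

To see that it is large, choose $x\ne0$ with $E_1x=x$. For $a\in\fk$ we have
$$
\langle a,[x,[z,x]]\rangle=\langle[a,x],[z,x]\rangle=-g(ax,zx)=g(x,azx).
$$
Note that a product of two or of three distinct $E_k$ is skew. If $a=E_1E_k$ or $a=E_2E_k$ with $k\ge3$, then $az$ is skew, so the right hand side vanishes. If $a=E_kE_l$ with $3\le k<l$, then
$$
g(x,azx)=g(E_1x,E_2E_kE_lx)=g(x,E_2E_kE_lx)=0 .
$$
Finally, for $a=z$ we get $-g(x,x)<0$. So $[x,[z,x]]$ is a negative multiple of $z$, and \eqref{eq:large} holds after rescaling $x$. In this case $\dim X=30$.
\er
\end{example}

\begin{rmk}\rm
The twistor spaces of real hyperbolic $2m$-manifolds arise from $\fg=\mathfrak{so}(2m,1)$, with $z$ a complex structure on $\fp=\R^{2m}$. Here $n_1=m$ and $n_2=\frac12m(m-1)$, so $z$ is positive for $m\ge3$. The space $\fv$ consists of the skew $z$-antilinear endomorphisms of $\R^{2m}$. For $m\ge3$ every vector is annihilated by a nonzero element of $\fv$. So by Lemma~\ref{le:sl2}~(i) the element $z$ is not large, which is consistent with the results of \cite{Ev}.
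\er
\end{rmk}

\section{From convex functions to the absence of spheres}\label{s:spheres}

In this section we fix a twistor element $z$ and a torsion free cocompact lattice $\Ga$. We denote the base points of $\TX$ and $\TM$ by $\tilde o$ and $o$, and write $a=a'+a''$ for the decomposition of $a\in\fm$ into its horizontal part $a'$ and its vertical part $a''$. The main result is Theorem~\ref{thm:main}.

\subsection{The Levi form of a function on the base}\label{ss:levi}\hspace{1mm}\\ \vspace{-3mm}

To a smooth function $f$ on an open subset of $\TM$ we associate the exact $2$-form
$$
\si_f:=-\rd\bigl(\rd(f\circ\pi)\circ J\bigr)
$$
on the preimage of this subset in $\TX$. We write $\nabla f\in\fp$ for the gradient of $f$ and $\nabla^2f$ for its Hessian.

\begin{lemma}\label{le:levi}
For all $a,b\in\fm$ we have
\begin{equation}\label{eq:sigma}
\si_f(a,b)=\nabla^2f(Ja',b')-\nabla^2f(a',Jb')+2\,\rd f\bigl(J[a'',b']-J[b'',a']\bigr).
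\end{equation}
In particular, the following holds.
\begin{enumerate}
\item[(i)] $\si_f(a,Ja)=\nabla^2f(a',a')+\nabla^2f(Ja',Ja')$.
\item[(ii)] If $a$ is vertical, then $\si_f(a,b)=g(\Phi a,b')$, where $\Phi:\fv\to\fp$ is given by $\Phi a:=-2J[a,\nabla f]$. Moreover, $\Phi J=-J\Phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F$ be the pullback of $f$ to $G$, and let elements of $\fg$ act on functions as left invariant vector fields. Then $\fk$ annihilates $F$, and $cF=\rd f(c)$ for $c\in\fp$. We claim that
\begin{equation}\label{eq:second}
a(cF)=\nabla^2f(a',c)+\rd f([a'',c])\qquad\forall\, a\in\fm,\ c\in\fp .
\end{equation}
Indeed, $a''(cF)=[a'',c]F$ because $a''F=0$. The expression $a'(cF)$ is symmetric in $a'$ and $c$ because $[a',c]\in\fk$. It agrees with the Hessian when $a'=c$, since the curves $t\mapsto\phi\exp(tc)K$ are geodesics.

The pullback to $G$ of the $1$-form $-\rd(f\circ\pi)\circ J$ is given by $\alpha(c)=-(Jc_\fp)F$ for $c\in\fg$. Since $[a,b]_\fp=[a'',b']-[b'',a']$, equation \eqref{eq:second} gives
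\begin{align*}
\si_f(a,b)&=a\bigl(\alpha(b)\bigr)-b\bigl(\alpha(a)\bigr)-\alpha([a,b])\\
&=-\nabla^2f(a',Jb')+\nabla^2f(b',Ja')\\
&\qquad+\rd f\bigl(-[a'',Jb']+[b'',Ja']+J[a'',b']-J[b'',a']\bigr).
\end{align*}
Now \eqref{eq:sigma} follows from Lemma~\ref{le:bracket}.

If $b=Ja$, then the last term in \eqref{eq:sigma} vanishes because $[a'',Ja']=[Ja'',a']$. This proves (i). If $a$ is vertical, then both $J$ and $\ad a$ are skew on $\fp$, so that
$$
\si_f(a,b)=2g\bigl(\nabla f,J[a,b']\bigr)=2g\bigl([a,J\nabla f],b'\bigr)=g(\Phi a,b').
$$
Finally, $\Phi Ja=-2[a,\nabla f]=-J\Phi a$, again by Lemma~\ref{le:bracket}.
\end{proof}

We call $f$ {\bf $2$-convex} if the trace of $\nabla^2f$ over every tangent $2$-plane is nonnegative.

\begin{cor}\label{cor:sub}
Let $u$ be a $J$-holomorphic map from a Riemann surface to $\TX$.
\begin{enumerate}
\item[(i)] If $f$ is $2$-convex near the image of $\pi\circ u$, then $f\circ\pi\circ u$ is subharmonic.
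\item[(ii)] If the domain of $u$ is closed and connected, then $\pi\circ u$ is constant.
\end{enumerate}
\end{cor}

\begin{proof}
In holomorphic coordinates $s+it$ we have $u^*\si_f=\Delta(f\circ\pi\circ u)\,\rd s\wedge\rd t$, where $\Delta=\partial_s^2+\partial_t^2$. So (i) follows from Lemma~\ref{le:levi}~(i), since $a'$ and $Ja'$ are orthogonal and of equal length. For (ii), let $f$ be half the squared distance from a point of $\TM$. This function is smooth, and $\nabla^2f\ge g$ because the curvature is nonpositive. Hence $0=\int u^*\si_f\ge\int|\rd(\pi\circ u)|^2$.
\end{proof}

\subsection{Tilting the almost complex structure}\label{ss:tilt}\hspace{1mm}\\ \vspace{-3mm}

We now assume that $z$ is large, and fix $x$ as in \eqref{eq:large}. Let
$$
f:=\tfrac12\dist\bigl(\,\cdot\,,\exp(-x)K\bigr)^2,\qquad\qquad\si:=\si_f .
$$
Then $\nabla^2f\ge g$ on all of $\TM$, and $\nabla f(o)=x$. By Lemma~\ref{le:levi}~(ii), the maps $\Phi$ form a smooth antilinear bundle map from the vertical to the horizontal subbundle of $\rT\TX$. By Lemma~\ref{le:sl2}~(i), this map is injective at $\tilde o$. So it is injective on every sufficiently small compact neighbourhood $W$ of $\tilde o$. Choose such a $W$, and a smooth function $\beta:\TX\to[0,1]$ with support in $W$ and $\beta(\tilde o)>0$.

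Define a $g$-symmetric endomorphism of $\rT\TX$ by
$$
Sa:=\Phi a''+\Phi^*a' ,
$$
where $\Phi^*$ is the adjoint of $\Phi$. Since $S$ anticommutes with $J$, the endomorphism $T:=-JS$ is also symmetric and anticommutes with $J$. It follows that
\begin{equation}\label{eq:Jt}
J_t:=J\exp(t\beta T),\qquad t\ge0,
\end{equation}
satisfies $J_t^2=-1$ and $\om(a,J_tb)=g(a,\exp(t\beta T)b)$. So $J_t$ is an $\om$-compatible almost complex structure on $\TX$. It equals $J$ outside $W$.

\begin{prop}\label{prop:tilt}
There is $t_0>0$ such that the following holds for $0<t\le t_0$.
\begin{enumerate}
\item[(i)] We have $\si(a,J_ta)\ge0$ for all $a\in\rT\TX$. The inequality is strict if $a\neq0$ is based at a point where $\beta>0$.
\item[(ii)] Every $J_t$-holomorphic map from a closed connected Riemann surface to $\TX$ that meets $\{\beta>0\}$ is constant.
\end{enumerate}
\end{prop}

\begin{proof}
Lemma~\ref{le:levi}~(i) gives $\si(a,Ja)\ge2|a'|^2$, which proves (i) at points where $\beta=0$. Now consider a point of $W$ at which $s:=t\beta$ lies in $(0,1]$. There we have $J_t=J+sS+O(s^2)$. Here and below, all constants are uniform over the compact set $W$.

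By Lemma~\ref{le:levi}~(ii) and the injectivity of $\Phi$ there are $c,C>0$ with
$$
\si(a'',Sa)=|\Phi a''|^2\ge2c|a''|^2,\qquad\qquad|\si(a',Sa)|\le C|a'|\,|a| .
$$
Since $|a'|\,|a|\le|a'|^2+|a'|\,|a''|$, we obtain $\si(a,Sa)\ge c|a''|^2-C'|a'|^2$ for some $C'$. Therefore, for some $C''$,
$$
\si(a,J_ta)\;\ge\;(2-C's)|a'|^2+cs|a''|^2-C''s^2|a|^2 .
$$
The right hand side is positive definite for all sufficiently small $s>0$. This proves (i).

If $u$ is as in (ii), then $u^*\si$ is nonnegative by (i). Its integral is zero since $\si$ is exact, so it vanishes identically. By the strict inequality in (i), $\rd u=0$ on the nonempty open set $u^{-1}(\{\beta>0\})$. Hence $u$ is constant by unique continuation \cite[\S2.3]{MS2}.
\end{proof}

\subsection{Confinement}\label{ss:conf}\hspace{1mm}\\ \vspace{-3mm}

Let $\ell>0$ be the minimal distance between distinct points of the orbit $\Ga o\subset\TM$. For $q\in\Ga o$ we denote by $B_\de(q)\subset\TM$ the closed ball of radius $\de$ around $q$. Notice that the next result makes no assumption on the area of the curve.

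\begin{prop}\label{prop:conf}
Suppose that $G$ has real rank one. Then the following holds for all sufficiently small $\de>0$. Let $J'$ be an almost complex structure on $\TX$ that equals $J$ outside $\bigcup_{q\in\Ga o}\pi^{-1}(B_\de(q))$, and let $u:\Sigma\to\TX$ be a $J'$-holomorphic map from a closed connected Riemann surface. Then $\pi\circ u$ meets at most one of the balls $B_\de(q)$.
\end{prop}

\begin{proof}
{\bf Step 1:} {\it Construction of barriers.}
Choose $\kappa>0$ such that the sectional curvature of $\TM$ is at most $-\kappa^2$. Let $r$ be the distance from a point of $\TM$. Away from this point, the Hessian comparison theorem gives
$$
\nabla^2r\;\ge\;\kappa\coth(\kappa r)\,(g-\rd r\otimes\rd r)\;\ge\;\max\{\kappa,1/r\}\,(g-\rd r\otimes\rd r).
$$
For a tangent $2$-plane $\Pi$, let $s:=\tr_\Pi(\rd r\otimes\rd r)\in[0,1]$. Then
\begin{equation}\label{eq:barrier}
\tr_\Pi\nabla^2r\ge\kappa(2-s)\ge\kappa,
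\qquad\qquad
\tr_\Pi\nabla^2\log r\ge\frac{(2-s)-s}{r^2}\ge0 .
\end{equation}
Since $r^2$ is smooth and $\TM$ is homogeneous, there is $\eta>0$, independent of the center, such that
\begin{equation}\label{eq:eta}
\eta\,\tr_\Pi\nabla^2(r^2)\le\kappa\qquad\text{on }\{r\le1\}.
\end{equation}
Put $\rho:=\min\{1,\ell/3\}$. We will prove the proposition for all $\de>0$ with
\begin{equation}\label{eq:delta}
\de<\rho^2\qquad\text{and}\qquad\sqrt\de+(1+\eta)\de<\tfrac12\eta\rho^2 .
\end{equation}
Note that $\de<\sqrt\de<\rho$.

\MS
\NI{\bf Step 2:} {\it Choice of an outermost ball.}
Let $v:=\pi\circ u$, and suppose that $v$ meets $B_\de(q_0)$ as well as another one of the balls. Let $r_0:=\dist(\cdot,q_0)$ and $R:=\max r_0\circ v$. Then $R\ge\ell-\de>\de$.

The points of $\Sigma$ that $v$ maps into none of the balls form an open set, which is not all of $\Sigma$. On this set $u$ is $J$-holomorphic. So $r_0\circ v$ is subharmonic there, by \eqref{eq:barrier} and Corollary~\ref{cor:sub}~(i). By the maximum principle, the value $R$ is attained at a point that $v$ maps into some ball $B_\de(q_1)$. Since $R>\de$, we have $q_1\ne q_0$. Writing $r_1:=\dist(\cdot,q_1)$, we conclude from the triangle inequality that
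\begin{equation}\label{eq:outer}
r_0\ge R-\de-r_1\quad\text{on }\TM .
\end{equation}

\MS
\NI{\bf Step 3:} {\it The curve cannot leave this ball.}
The open shell $\mathcal S:=\{\de<r_1<\rho\}$ is disjoint from all the balls, because $\ell-\de>\rho$. On its closure we consider the function
$$
\psi:=r_0-\eta\,r_1^2+\eps\log r_1,\qquad\qquad\eps:=\frac{\eta\rho^2}{|\log\de|}.
$$
It is $2$-convex by \eqref{eq:barrier} and \eqref{eq:eta}. Hence $\psi\circ v$ is subharmonic on the open set $v^{-1}(\mathcal S)\subsetneq\Sigma$.

On the boundary of this set, $r_1\circ v$ equals $\de$ or $\rho$. In the first case we have $\eps\log r_1=-\eta\rho^2$. In the second case we have $\eta r_1^2=\eta\rho^2$ and $\log r_1\le0$. Since $r_0\circ v\le R$, in both cases $\psi\circ v\le R-\eta\rho^2$. So the maximum principle gives
$$
\psi\circ v\le R-\eta\rho^2\qquad\text{on }v^{-1}(\mathcal S).
$$
On the other hand, the image of $v$ is connected and meets both $B_\de(q_1)$ and $B_\de(q_0)$. So it contains a point with $r_1=\sqrt\de$, and this point lies in $\mathcal S$. At this point \eqref{eq:outer} and \eqref{eq:delta} give
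$$
\psi\;\ge\;R-\de-\sqrt\de-\eta\de-\tfrac12\eta\rho^2\;>\;R-\eta\rho^2 .
$$
This contradiction completes the proof.
\end{proof}

\subsection{Vanishing of the Gromov--Witten invariants}\label{ss:A}\hspace{1mm}\\ \vspace{-3mm}

\begin{theorem}\label{thm:main}
Let $z$ be a large twistor element, let $\Ga\subset G$ be a torsion free cocompact lattice, and let $p\in X=\Ga\backslash G/H$. Then there are an open neighbourhood $U$ of $p$ and a smooth family $(J_t^\Ga)_{0\le t\le t_0}$ of $\om$-compatible almost complex structures on $X$, with $J^\Ga_0=J$, such that the following holds.
\begin{enumerate}
\item[(i)] For each $\Lambda>0$ and all sufficiently small $t>0$, no nonconstant $J^\Ga_t$-holomorphic sphere of area at most $\Lambda$ meets $U$.
\item[(ii)] If $G$ has real rank one and $0<t\le t_0$, then no nonconstant $J_t^\Ga$-holomorphic sphere meets $U$.
\end{enumerate}
\end{theorem}

\begin{proof}
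After replacing $\Ga$ by a conjugate, we may assume that $p$ is the image of $\tilde o$. Choose $0<\de<\ell/3$. If $G$ has real rank one, take $\de$ so small that Proposition~\ref{prop:conf} applies. Then choose $W$ and $\beta$ as in \S\ref{ss:tilt} with $\pi(W)\subset B_\de(o)$, and let $J_t$ and $t_0$ be as in \eqref{eq:Jt} and Proposition~\ref{prop:tilt}.

The sets $\ga W$ for $\ga\in\Ga$ are disjoint and form a locally finite family. So there is a unique $\Ga$-invariant almost complex structure $J_t^\Ga$ on $\TX$ that equals $J_t$ on $W$ and equals $J$ outside $\Ga W$. It descends to $X$. Let $U\subset X$ be the image of $\{\beta>0\}$.

Suppose that $0<t\le t_0$ and that $u:S^2\to X$ is a nonconstant $J_t^\Ga$-holomorphic sphere that meets $U$. Since $S^2$ is simply connected, $u$ has a lift $\tilde u:S^2\to\TX$ that meets $\{\beta>0\}$. In particular, $\pi\circ\tilde u$ meets $B_\de(o)$. If it met no other ball $B_\de(\ga o)$, then $\tilde u$ would be $J_t$-holomorphic, contrary to Proposition~\ref{prop:tilt}~(ii). Hence
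\begin{equation}\label{eq:two}
\pi\circ\tilde u\ \text{ meets at least two of the balls }B_\de(q),\ q\in\Ga o .
\end{equation}
In the rank one case this contradicts Proposition~\ref{prop:conf}, which proves (ii).

If (i) fails, then there is a sequence of such spheres $u_k$ with areas at most $\Lambda$ and parameters $t_k\to0$. By Gromov compactness \cite[Chapter~5]{MS2}, a subsequence converges to a $J$-holomorphic stable map of genus zero. Each component of the limit lifts to $\TX$, so by Corollary~\ref{cor:sub}~(ii) it lies in a fiber of $X\to M$. Since the limit is connected, the projections of the $u_k$ to $M$ converge uniformly to a constant along the subsequence. The diameters of the images of $\pi\circ\tilde u_k$ then tend to zero. But \eqref{eq:two} shows that these diameters are at least $\ell-2\de>0$. This proves (i).
\end{proof}

To pass to Gromov--Witten invariants we need only two properties of their construction. First, the virtual fundamental class is a \v Cech homology class of the moduli space itself, as in \cite[Theorem~A]{MW}. Second, the resulting numbers are independent of the tame almost complex structure. For moduli spaces of stable maps, these properties are established in \cite{Pa} and \cite{HS}.

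\begin{cor}\label{cor:gw}
If $z$ is large, then every genus zero Gromov--Witten invariant of $X$ in a class $A\ne0$ with a point constraint vanishes.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:main}~(i) with $\Lambda\ge\om(A)$, and let $\overline{\mathcal M}$ be the resulting moduli space of genus zero $J_t^\Ga$-holomorphic stable maps in class $A$ with $k\ge1$ marked points. Every point in the image of such a map lies on a nonconstant component, and this component has area at most $\Lambda$. So the first evaluation map $\ev_1:\overline{\mathcal M}\to X$ takes values in $X\smallsetminus\{p\}$. The Poincar\'e dual of a point restricts to zero on $X\smallsetminus\{p\}$. Hence its pullback by $\ev_1$ vanishes in $\check H^*(\overline{\mathcal M};\Q)$, and so does the product of this pullback with any other class.
\end{proof}

\begin{proof}[Proof of Theorem~A]
Example~\ref{ex:sp} with $(m,q)=(2,1)$ and Example~\ref{ex:f4} provide twistor elements that are positive and large, in groups of real rank one. The associated manifolds have dimensions $14$ and $30$. By Lemma~\ref{le:c1} we can rescale $\om$ by a positive constant so that $c_1(X)=[\om]$. The two assertions now follow from Theorem~\ref{thm:main}~(ii) and Corollary~\ref{cor:gw}.

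Next, consider a product of copies of these manifolds, with the product of the structures $J'=J_t^\Ga$ and the product of the open sets $U$. It again satisfies $c_1=[\om]$. A nonconstant sphere in the product has a nonconstant projection to some factor, so it misses the product of the open sets. The invariants with a point constraint then vanish as in the proof of Corollary~\ref{cor:gw}. Finally, every integer $n\ge84$ is of the form $7k+15l$ with integers $k,l\ge0$.
\end{proof}

\begin{rmk}\rm
(i) By Corollary~\ref{cor:gw}, the compact quotients associated with $\mathfrak{sp}(2q,q)$ are monotone and not uniruled for every $q\ge1$. Real rank one was needed only to find a single almost complex structure that excludes spheres of all areas.

\MS
\NI(ii) The following picture suggested the $14$-dimensional example, though the proofs do not use it. The fiber ${\rm Sp}(2)/{\rm U}(2)$ is the Grassmannian of Lagrangian planes in $\C^4$. Its normal bundle in $X$ is the sum of two copies of the tautological bundle. The total space of this sum has $c_1=3-2=1$ on lines in the fiber. However, it maps birationally onto the affine quadric of isotropic pairs of vectors in $\C^4$, so its rational curves sweep out only a divisor. Thus near a fiber $X$ resembles a blowup, and the cocompact lattice closes up this local model without losing monotonicity.
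\er
\end{rmk}

\section{Large symplectic balls}\label{s:width}

Recall that the {\bf Gromov width} of a symplectic manifold is the supremum of the capacities $\pi r^2$ of the standard balls of the same dimension that embed into it symplectically.

\subsection{Degeneration to a nilpotent orbit}\hspace{1mm}\\ \vspace{-3mm}

The adjoint orbit $\mathcal O_\xi\subset\fg$ of any element $\xi$ carries the invariant Kirillov--Kostant--Souriau symplectic form, given at $\xi$ by $([a,\xi],[b,\xi])\mapsto\langle\xi,[a,b]\rangle$. For $c>0$, the map
\begin{equation}\label{eq:orbit}
\TX\longrightarrow\mathcal O_{cz},\qquad\phi H\longmapsto\Ad(\phi)(cz),
\end{equation}
is a covering, and it pulls this form back to $c\,\om$.

\begin{prop}\label{prop:width}
If $z$ is large, then $(\TX,\om)$ has infinite Gromov width.
\end{prop}

\begin{proof}
Let $x$ satisfy \eqref{eq:large}, and put $\xi_s:=z+sx$ for $0\le s\le1$. Lemma~\ref{le:sl2}~(ii) with $\tanh t=s$ shows that
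$$
\mathcal O_{\xi_s}=\mathcal O_{c(s)z},\qquad c(s):=\sqrt{1-s^2},\qquad\text{for }s<1 .
$$
Together with Lemma~\ref{le:sl2}~(iii), this implies that all the orbits $\mathcal O_{\xi_s}$, including $\mathcal O_{\xi_1}$, have the dimension of $\TX$.

Choose a complement $\fw\subset\fg$ to the centralizer of $\xi_1$, and define
$$
\varphi_s:\fw\longrightarrow\mathcal O_{\xi_s},\qquad w\longmapsto\Ad(\exp w)\,\xi_s .
$$
The map $(s,w)\mapsto(s,\varphi_s(w))\in\R\times\fg$ is an immersion at $(1,0)$. So there is a ball $D\subset\fw$ around $0$ such that $\varphi_s|_D$ is an embedding for all $s$ close to $1$. By the equality of dimensions, these are open embeddings into the orbits.

The pullback of the symplectic form of $\mathcal O_{\xi_s}$ by $\varphi_s$ is $\om_s=-\exp^*\rd\langle\xi_s,\theta\rangle$, where $\theta$ is the Maurer--Cartan form. Thus the $\om_s$ form a smooth family of symplectic forms on $D$ up to and including $s=1$. By Darboux's theorem with parameters, there is $\lambda>0$ such that $(D,\om_s)$ contains a standard ball of capacity $\lambda$ for all $s$ close to $1$.

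For $s<1$ this ball lifts through the covering \eqref{eq:orbit} to a ball of capacity $\lambda$ in $(\TX,c(s)\om)$. So $(\TX,\om)$ contains a ball of capacity $\lambda/c(s)$, and this number tends to infinity as $s\to1$.
\end{proof}

\begin{proof}[Proof of Theorem~B]
By Proposition~\ref{prop:width} and Example~\ref{ex:sp}, $\TX$ contains a closed symplectic ball $Q$ of any prescribed capacity. Since $\Ga$ acts properly discontinuously, there are only finitely many $\ga\in\Ga\smallsetminus\{1\}$ with $\ga Q\cap Q\ne\emptyset$. The group $\Ga$ is finitely generated and linear, so it is residually finite by Malcev's theorem. Hence it has a subgroup $\Ga'$ of finite index that contains none of these elements. Then $Q$ embeds into the finite cover $\Ga'\backslash\TX$ of $X$.
\end{proof}

\appendix
\section{An aspherical manifold with positive curves}\label{s:asph}

This appendix proves Proposition~C. We start from Kuga's families of abelian varieties over Shimura curves and reverse the orientation of the base. This changes the sign of the degree of the vertical tangent bundle.

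\begin{proof}[Proof of Proposition~C]
{\bf Step 1:} {\it The manifold.}
Let $\mathcal R$ be an order in an indefinite quaternion division algebra over $\Q$, viewed as a lattice in the algebra $M_2(\R)$. Its elements of determinant one form a cocompact lattice in ${\rm SL}_2(\R)$. Let $\Ga$ be a torsion free subgroup of finite index in this lattice. Under left multiplication we have $M_2(\R)=\R^2\oplus\R^2$. So $\Ga$ acts on $V:=(\R^2)^{\oplus4}$, and it preserves the lattice $\mathcal L:=\mathcal R\oplus\mathcal R$ as well as the sum $\om_V$ of the four area forms. It fixes no nonzero vector of $V$.

We identify the hyperbolic plane $\mathbf H$ with the space of positively oriented complex structures on $\R^2$. Then $\Sigma:=\Ga\backslash\mathbf H$ is a closed surface of some genus $h\ge2$. The flat bundle $L:=\Ga\backslash(\mathbf H\times\R^2)$ over $\Sigma$ is a complex line bundle in a tautological way. A tangent vector to $\mathbf H$ at $\tau$ is a $\tau$-antilinear endomorphism of $\R^2$, which identifies $\rT\Sigma$ with $L^{\otimes2}$. We give $\Sigma$ the conjugate of the resulting complex structure. Then $\rT\Sigma\cong L^{\otimes-2}$, and so $\deg L=h-1$.

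Let $\om_\Sigma$ be a positive area form on $\Sigma$, and set
$$
Y:=\Ga\backslash(\mathbf H\times V/\mathcal L),\qquad\qquad\om:=\om_\Sigma+\om_V .
$$
This is a closed symplectic $10$-manifold with contractible universal cover. The flat connection splits $\rT Y$ as the pullback of $\rT\Sigma\oplus L^{\oplus4}$. This defines a compatible almost complex structure $J$ for which $Y\to\Sigma$ is holomorphic. Moreover, $c_1(Y)$ is the pullback of a class on $\Sigma$ of degree
$$
(2-2h)+4(h-1)=2h-2>0 .
$$
Hence $c_1(Y)\cdot[\om]^4>0$, and the class $A$ of the zero section satisfies $c_1(A)=2h-2>0$.

\MS
\NI{\bf Step 2:} {\it The invariant.}
Consider an unmarked stable map of genus $h$ in class $A$. It has degree one over $\Sigma$, so one of its components is a section. This component carries all of the genus. Any other components would be spheres, hence constant, and they are excluded by stability. So the stable map is a $J$-holomorphic section $u$.

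The closed form $\om_V$ vanishes on the zero section, so $\int u^*\om_V=0$. Since the vertical part of $\rd u$ is complex linear, $u^*\om_V$ is nonnegative and vanishes only where this vertical part does. Therefore $u$ is flat. Flat sections correspond to fixed points of $\Ga$ on the torus $V/\mathcal L$, and there are finitely many of them because $V^\Ga=0$.

The normal Cauchy--Riemann operator of a flat section is $\zeta\mapsto(\rd\zeta)^{0,1}$, where $\rd$ is the flat connection on $L^{\oplus4}$. Its index is $2\bigl(4\deg L+4(1-h)\bigr)=0$. For every section $\zeta$ of $L^{\oplus4}$ we have $\int\zeta^*\om_V=0$ by Stokes' theorem. So, as above, an element of the kernel is flat, and hence zero. Thus all the flat sections are regular. They count with the same sign, since they have the same normal operator.

It follows that the genus $h$ invariant in class $A$ is, up to sign, the number of flat sections in this class. It is nonzero because the zero section is one of them.
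\end{proof}

\begin{thebibliography}{MS12}

\bibitem[BV]{BV} D.~Barbasch and D.~Vogan, The local structure of characters, {\it J. Funct. Anal.} {\bf 37} (1980).

\bibitem[Bo]{Bo} A.~Borel, Compact Clifford--Klein forms of symmetric spaces, {\it Topology} {\bf 2} (1963).

\bibitem[BR]{BR} F.~Burstall and J.~Rawnsley, {\it Twistor theory for Riemannian symmetric spaces}, Lecture Notes in Math. 1424, Springer, 1990.

\bibitem[DV]{DV} A.~Della Vedova, Special homogeneous almost complex structures on symplectic manifolds, {\it J. Symplectic Geom.} {\bf 17} (2019).

\bibitem[DG]{DG} A.~Della Vedova and A.~Gatti, Almost K\"ahler geometry of adjoint orbits of semisimple Lie groups, {\it Math. Z.} {\bf 301} (2022).

\bibitem[ES]{ES} J.~Eells and S.~Salamon, Twistorial construction of harmonic maps of surfaces into four-manifolds, {\it Ann. Scuola Norm. Sup. Pisa} {\bf 12} (1985).

\bibitem[Ev]{Ev} J.~D.~Evans, Quantum cohomology of twistor spaces and their Lagrangian submanifolds, {\it J. Differential Geom.} {\bf 96} (2014).

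\bibitem[FP]{FP} J.~Fine and D.~Panov, Hyperbolic geometry and non-K\"ahler manifolds with trivial canonical bundle, {\it Geom. Topol.} {\bf 14} (2010).

\bibitem[Gr]{Gr} M.~Gromov, Pseudo holomorphic curves in symplectic manifolds, {\it Invent. Math.} {\bf 82} (1985).

\bibitem[HL]{HL} F.~R.~Harvey and H.~B.~Lawson, $p$-convexity, $p$-plurisubharmonicity and the Levi problem, {\it Indiana Univ. Math. J.} {\bf 62} (2013).

\bibitem[Hi]{Hi} S.~Hildebrandt, Maximum principles for minimal surfaces and for surfaces of continuous mean curvature, {\it Math. Z.} {\bf 128} (1972).

\bibitem[HS]{HS} A.~Hirschi and M.~Swaminathan, Global Kuranishi charts and a product formula in symplectic Gromov--Witten theory, arXiv:2212.11797.

\bibitem[Ho]{Ho} D.~Holmes, Hamiltonian GKM spaces via Gromov--Witten theory, arXiv:2611.14020.

\bibitem[HLR]{HLR} J.~Hu, T.-J.~Li and Y.~Ruan, Birational cobordism invariance of uniruled symplectic manifolds, {\it Invent. Math.} {\bf 172} (2008).

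\bibitem[Ko]{Ko} J.~Koll\'ar, Low degree polynomial equations: arithmetic, geometry and topology, in {\it European Congress of Mathematics (Budapest, 1996)}, Vol.~I, Birkh\"auser, 1998.

\bibitem[Le]{Lee} J.~Lee, Family Gromov--Witten invariants for K\"ahler surfaces, {\it Duke Math. J.} {\bf 123} (2004).

\bibitem[LR]{LR} T.-J.~Li and Y.~Ruan, Symplectic birational geometry, in {\it New perspectives and challenges in symplectic field theory}, CRM Proc. Lecture Notes 49, Amer. Math. Soc., 2009.

\bibitem[Li]{Liu} A.-K.~Liu, Some new applications of general wall crossing formula, Gompf's conjecture and its applications, {\it Math. Res. Lett.} {\bf 3} (1996).

\bibitem[Mc]{Mc} D.~McDuff, Hamiltonian $S^1$-manifolds are uniruled, {\it Duke Math. J.} {\bf 146} (2009).

\bibitem[MS12]{MS2} D.~McDuff and D.~Salamon, {\it $J$-holomorphic curves and symplectic topology}, 2nd edition, Amer. Math. Soc., 2012.

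\bibitem[MS17]{MS1} D.~McDuff and D.~Salamon, {\it Introduction to symplectic topology}, 3rd edition, Oxford Univ. Press, 2017.

\bibitem[MW]{MW} D.~McDuff and K.~Wehrheim, Smooth Kuranishi atlases with isotropy, {\it Geom. Topol.} {\bf 21} (2017).

\bibitem[MM]{MM} Y.~Miyaoka and S.~Mori, A numerical criterion for uniruledness, {\it Ann. of Math.} {\bf 124} (1986).

\bibitem[Mo]{Mo} S.~Mori, Projective manifolds with ample tangent bundles, {\it Ann. of Math.} {\bf 110} (1979).

\bibitem[OO]{OO} H.~Ohta and K.~Ono, Notes on symplectic $4$-manifolds with $b_2^+=1$, II, {\it Internat. J. Math.} {\bf 7} (1996).

\bibitem[Pa]{Pa} J.~Pardon, An algebraic approach to virtual fundamental cycles on moduli spaces of pseudo-holomorphic curves, {\it Geom. Topol.} {\bf 20} (2016).

\bibitem[Re]{Re} A.~Reznikov, Symplectic twistor spaces, {\it Ann. Global Anal. Geom.} {\bf 11} (1993).

\bibitem[Ru]{Ru} Y.~Ruan, Virtual neighborhoods and pseudo-holomorphic curves, {\it Turkish J. Math.} {\bf 23} (1999).

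\bibitem[Ta]{Ta} N.~Tausik, Gromov--Witten nonvanishing and symplectic deformations of toric varieties, arXiv:2611.13422.

\end{thebibliography}

\end{document}
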